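# Modular invariance and Cardy's formula for conformal nets, by conformal welding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the characters of every completely rational conformal net converge and transform under $\tau\mapsto-1/\tau$ by the $S$-matrix of its braiding. This settles a conjecture going back to Gabbiani and Fröhlich. For an arbitrary conformal net of index $\mu\in[1,\infty]$, we prove that $e^{-\pi c/12t}\operatorname{Tr}e^{-2\pi tL_0}\to\mu^{-1/2}$ as $t\downarrow0$. The proofs combine the conformal welding method of Gawędzki and Kozłowski with an identity in a noncommutative $L^4$-space.

## 1. Introduction

A *conformal net* $\mathcal A$ is an irreducible, local, diffeomorphism covariant net of von Neumann algebras on $S^1$. Let $c$ be its central charge. Cut the circle into consecutive intervals $I_1,\dots,I_4$, and let $\mu$ be the Jones index of
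$$\mathcal A(I_1)\vee\mathcal A(I_3)\subset(\mathcal A(I_2)\vee\mathcal A(I_4))'.$$
The net is *completely rational* if $\mu<\infty$. Its irreducible representations $(\pi_j,H_j)$, of dimensions $d_j$, are then the simple objects of a modular tensor category [KLM]. Rehren's matrix [Re] is
$$S_{jk}=\mu^{-1/2}\operatorname{Tr}(\text{monodromy of }j\text{ and }k),\qquad S_{0j}=d_j\mu^{-1/2},$$
where $0$ denotes the vacuum. Put $\chi_j(\tau)=\operatorname{Tr}_{H_j}e^{2\pi i\tau(L_0-c/24)}$.

The *modularity conjecture* says that the $\chi_j$ converge and transform by $S$. See [GF, p. 625], [KL] and [Ka, Conjecture 9.1].

### Previous results

* The conjecture holds for the $SU(N)_k$ nets and for $c<1$, and it passes to irreducible extensions [KL].
* For strongly rational vertex operator algebras (VOAs) the analogous statement is due to Zhu and Huang [Zh, Hu]. By the recent preprint [OAI], a simple unitary VOA of this kind generates a completely rational net with the same braided category. This gives the conjecture for those nets.
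* Henriques and Tener proved that $\chi_0$ converges for every net [HT2], and that every net comes from a unitary VOA [HT1]. To my knowledge, this VOA is not known to be rational or $C_2$-cofinite when $\mu<\infty$, so Zhu's theorem does not apply.
* For completely rational nets, the central charge is determined modulo $4$ by the representation category [KLX, Xu1].
* Longo proved an analogue of the Kac–Wakimoto formula with dilations in place of rotations [Lo]. Xu recently recovered $c$ and $\mu$ from the mutual information of a completely rational net [Xu2].

### New results

**Theorem A.** *Let $\mathcal A$ be completely rational. Then every $\chi_j$ converges on the upper half-plane, and*
$$\chi_j(-1/\tau)=\sum_kS_{jk}\,\chi_k(\tau).$$

**Theorem B.** *For every conformal net,*
$$\lim_{t\downarrow0}\;e^{-\pi c/(12t)}\operatorname{Tr}_{H_0}e^{-2\pi tL_0}=\mu^{-1/2},$$
*with the value $0$ when $\mu=\infty$.*

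So $c$ and the vacuum character determine $\mu$, and they decide whether the net is completely rational. Kawahigashi and Longo [KL] derived this limit assuming modularity, and conjectured a rationality criterion of this kind. Our criterion differs from theirs in that the leading exponent is fixed at Cardy's value.

**Corollary C.**

1. *For every conformal net, $\dim\ker(L_0-n)=O\big(e^{2\pi\sqrt{cn/6}}\big)$ on $H_0$.*
2. *If $\mu<\infty$, the Kac–Wakimoto formula $\lim_{t\downarrow0}\chi_j(it)/\chi_0(it)=d_j$ holds.*
3. *If $\mu<\infty$ and $h_j$ is the lowest weight of $H_j$, then $\sum_jd_j^2e^{2\pi ih_j}=\mu^{1/2}e^{2\pi ic/8}$. Thus the category determines $c$ modulo $8$.*
4. *The only conformal nets with $\mu=1$ and $0<c<24$ are those of the lattices $E_8$, $E_8\oplus E_8$ and $D_{16}^+$.*

### Method

In their work on energy transport, Gawędzki and Kozłowski [GK] reduce $\operatorname{Tr}\,U(f)q^{L_0}$ to an ordinary character, building on ideas of Segal and of Fewster and Hollands [FH]. They uniformize a welded surface and differentiate along a path of weldings. A Ward identity shows that only two things change: the modulus, and a Schwarzian term proportional to $c$. In Section 3 we apply this idea to bounded charged operators.

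We then construct an element $R$ of a noncommutative $L^4$-space which represents a rectangle. The products $RR^*$ and $R^*R$ represent the two annuli obtained by doubling it. The identity $\|RR^*\|_2=\|R^*R\|_2$ becomes the $S$-transformation.

The underlying picture of a torus as a correlator of four twist fields is classical [DFMS]. Its relation to the index is discussed in [BCKLM].

## 2. Preliminaries

Inner products are antilinear in the first variable. We write $\omega_\xi=\langle\xi,\cdot\,\xi\rangle$ and $\omega=\omega_\Omega$, where $\Omega$ is the vacuum vector. Sectors $j\neq0$ are considered only when $\mu<\infty$.

### 2.1 Known facts about nets

**(N1)** Haag duality and the Reeh–Schlieder and Bisognano–Wichmann properties hold. The local algebras are type III factors [GF]. The split property holds [MTW]. On $H_0$, the operator $e^{-\beta L_0}$ is trace class for all $\beta>0$ [HT2].

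**(N2)** Let $\mu<\infty$. Then $\mathcal A$ is strongly additive [LX]. The two-interval inclusion $N\subset M$ is irreducible, and $L^2(M)$ is a direct sum of irreducible $N$–$N$ bimodules, exactly one for each sector [KLM]. Localized endomorphisms representing the sectors restrict to irreducible, pairwise inequivalent endomorphisms of the local algebra, of index $d_j^2$ [GL].

**(N3)** Let $\widetilde{\rm Diff}$ be the universal cover of ${\rm Diff}_+(S^1)$. A single central extension of it acts on all $H_j$ by positive energy representations $U_j$ of central charge $c$. If $\gamma$ is supported in an interval, then $U_j(\gamma)=\pi_j(U_0(\gamma))$ [We, He, Gu].

For a smooth complex vector field $v=\sum v_nz^{n+1}\partial_z$ on $S^1$, put $L(v)=\sum v_nL_n$. It acts on the Fréchet space $H_j^\infty=\bigcap_n\operatorname{Dom}L_0^n$, continuously in $v$ and in the vector. On this space $L(v)^*=-L(v^\natural)$, where $v^\natural$ is the reflection of $v$ in $S^1$. For a smooth path $\gamma_s$, phases can be chosen so that on smooth vectors
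$$\tfrac{d}{ds}U(\gamma_s)=L(\dot\gamma_s\circ\gamma_s^{-1})U(\gamma_s),\qquad U(\gamma)L(v)U(\gamma)^*=L(\gamma_*v)+c\,\beta(\gamma,v).\tag{1}$$
The Schwarzian cocycle $\beta$ does not depend on the representation [GW, TL].

### 2.2 Möbius geometry

Let $\mathbb D$ be the unit disc, $I$ the upper semicircle and $B$ the upper half-plane. Closures are taken in the Riemann sphere.

Let $\delta_t$ be multiplication by $e^{2\pi t}$ in the coordinate $(1+z)/(1-z)$. In a positive energy representation $U$ of the universal cover of the Möbius group, define $\Delta^{it}=U(\delta_t)$. On $H_0$, the operator $\Delta$ is the modular operator of $(\mathcal A(I),\Omega)$. Put
$$r(z)=\delta_{-i/4}(z)=\frac{z-i}{1-iz},\qquad g_b(z)=r^{-1}\big(e^{-b}r(z)\big).$$
Then $r(B)=\mathbb D$ and $r(I)=(-1,1)$. For $b>0$, the map $g_b$ preserves $S^1$ and shrinks $I$ towards $i$. We use the inclusions [BDL, §3]
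$$\Delta^{1/4}U(g_b)\supset e^{-bL_0}\Delta^{1/4},\qquad \Delta^{1/2}U(g_b)\supset U(g_{-b})\Delta^{1/2}\qquad(b\ge0).\tag{2}$$

Suppose $L_1\zeta_0=0$ and $L_0\zeta_0=h\zeta_0$. Then $\zeta(z)=e^{zL_{-1}}\zeta_0$ is a holomorphic function from $\mathbb D$ to the smooth vectors, and $U(g)\zeta(z)=g'(z)^h\zeta(gz)$. For $z$ in the lower half of $\mathbb D$, analytic continuation gives
$$\Delta^{iw}\zeta(z)=\delta_w'(z)^h\,\zeta(\delta_wz),\qquad0\le\operatorname{Im}w\le\tfrac14.\tag{3}$$

### 2.3 Weights

Let $\Psi$ be a normal faithful semifinite weight on a von Neumann algebra $M$, with GNS map $\Lambda$. Put $\mathfrak n=\{a:\Psi(a^*a)<\infty\}$, $\mathfrak m=\operatorname{span}\mathfrak n^*\mathfrak n$, and
$$\widehat m=\Delta_\Psi^{1/4}\Lambda(m)\in L^2(M)\qquad(m\in\mathfrak m).$$
The vectors $\widehat m$ with $m\ge0$ are dense in the self-dual positive cone. We say that a normal positive functional $f$ has *$L^2$-density* $h$ if $f(m)=\langle h,\widehat m\rangle$ for all $m\in\mathfrak m$. Such an $h$ is unique and positive.

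We use Haagerup's $L^p$-spaces, and denote a weight and its Haagerup operator by the same letter. The following facts are standard [Te, GoL].

**(W1)** For $a\in\mathfrak n$, the closure of $a\Psi^{1/4}$ lies in $L^4(M)$, and $\widehat{a^*a'}=(a\Psi^{1/4})^*(a'\Psi^{1/4})$. In particular, if $\Psi$ is finite, then $f$ has $L^2$-density $h$ exactly when $f=\Psi^{1/4}h\Psi^{1/4}$.

**(W2)** The map $x\mapsto f_x=\Psi^{1/2}x\Psi^{1/2}$ is a bijection from $\{x:0\le x\le1,\ \Psi(x)<\infty\}$ onto the normal positive functionals $f\le\Psi$. The functional $f_x$ has $L^2$-density $\widehat x$, and $f_x(1)=\Psi(x)$.

The next lemma is a version of an argument in [Lo, KL].

**Lemma 1.** *Let $N\subset M$ be factors, with faithful normal states $\varphi$ on $N$ and $\tilde\varphi$ on $M'$. Let $D$ be a positive nonsingular operator such that $\operatorname{Ad}D^{it}$ restricts to $\sigma_t^\varphi$ on $N$ and to $\sigma^{\tilde\varphi}_{-t}$ on $M'$. Suppose that conjugation by a unitary $G$ exchanges $(N,\varphi)$ with $(M',\tilde\varphi)$, and $D$ with $D^{-1}$.*

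*Then $D$ is the spatial derivative $d\Psi/d\tilde\varphi$ of a weight $\Psi$ on $M$. If $\Psi(1)<\infty$, then $[M:N]<\infty$. If $N\subset M$ is irreducible of finite index, with conditional expectation $E$, then $\Psi=[M:N]^{1/2}\varphi\circ E$.*

*Proof.* The weight exists by [Co], and $\sigma_t^\Psi=\operatorname{Ad}D^{it}$. This restricts to $\sigma_t^\varphi$ on $N$, so $\Psi=\varphi\circ T$ for an operator-valued weight $T:M\to N$ [Ha].

The dual weight $T^{-1}:N'\to M'$ satisfies $d(\tilde\varphi\circ T^{-1})/d\varphi=D^{-1}=GDG^*$. Hence $\tilde\varphi\circ T^{-1}=\Psi\circ\operatorname{Ad}G^*$, and $T^{-1}(1)=T(1)=\Psi(1)$. If this number is finite, the expectation $T/\Psi(1)$ has Kosaki index $\Psi(1)^2$ [Ko].

For an irreducible inclusion with an expectation $E$, every normal faithful semifinite operator-valued weight is a multiple of $E$. This gives the last claim. ∎

### 2.4 Charged operators

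For an interval $J$, let
$$X_j(J)=\{V\in B(H_0,H_j):\ Va=\pi_j(a)V\text{ for all }a\in\mathcal A(J')\},\qquad X_j=X_j(I).$$
This space contains a unitary $V$, and equals $V\mathcal A(J)$. For $\gamma\in\widetilde{\rm Diff}$, put $\gamma(V)=U_j(\gamma)VU_0(\gamma)^*\in X_j(\gamma J)$. By (N3), this depends only on the restriction of the lifted map $\gamma$ to $J$.

Let $E_j:\pi_j(\mathcal A(J'))'\to\pi_j(\mathcal A(J))\cong\mathcal A(J)$ be the unique conditional expectation. Apply Lemma 1 on $H_j$, with $J=I$, $D=\Delta$ and $G=e^{i\pi L_0}$. By the definition of the spatial derivative, we obtain Longo's formula
$$\langle\Delta^{1/2}V'\Omega,\Delta^{1/2}V\Omega\rangle=d_j\,\omega\big(E_j(VV'^*)\big)\qquad(V,V'\in X_j).\tag{4}$$

Write
$$[V]=\Delta^{1/4}V\Omega.$$
This is a charged analogue of the "worm insertions" of [HT1]. The space $X_j\Omega$ is dense and $\Delta^{it}$-invariant, so it is a core for $\Delta^{1/4}$ and for $\Delta^{1/2}$. Hence the vectors $[V]$ are dense in $H_j$, and so are the vectors $\Delta^{1/2}V\Omega$. By (4) and (2),
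$$\|[V]\|^2\le d_j^{1/2}\|V\|\,\|V\Omega\|,\qquad[g_b(V)]=e^{-bL_0}[V]\quad(b\geq 0).\tag{5}$$

## 3. Conformal welding

**Lemma 2 (Ward identity).** *Let $\gamma_s$ be a smooth path in $\widetilde{\rm Diff}$ with $\gamma_s(I)=I$. Suppose that $\dot\gamma_s\circ\gamma_s^{-1}$ agrees on $I$ with a smooth family of vector fields $v_s$, holomorphic near $\overline B$. Let $W\in X_j(J)$ with $\overline J\subset I$. Then $s\mapsto[\gamma_s(W)]$ is a $C^1$ path in $H_j^\infty$, and*
$$\tfrac d{ds}[\gamma_s(W)]=L(r_*v_s)[\gamma_s(W)].$$

*Proof.* Put $W_s=\gamma_s(W)$. Locally in $s$, we have $W_s\in X_j(g_\varepsilon I)$ for some $\varepsilon>0$. By (5), the path $[W_s]=e^{-\varepsilon L_0}[g_{-\varepsilon}(W_s)]$ is continuous in $H_j^\infty$.

Take $\zeta=\zeta(z)$ as in (3), and put $\eta=\Delta^{-1/4}\zeta$. Such vectors $\eta$ are total in $H_j$, because $H_j$ is a direct sum of lowest weight Möbius representations. Fix $s$. For a smooth complex field $f$ on $S^1$, define
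$$C(f)=\langle L(f)^*\zeta,W_s\Omega\rangle-\langle\zeta,W_sL(f)\Omega\rangle .$$
By (1), $\frac d{ds}\langle\eta,[W_s]\rangle=C(\dot\gamma_s\circ\gamma_s^{-1})$. By (N3), $C(f)$ depends only on $f|_I$. We claim that, for every $v$ holomorphic near $\overline B$,
$$C(v|_I)=\langle L(r_*v)^*\eta,[W_s]\rangle.\tag{6}$$

First let $v$ be rational, with its only pole at $-2i$. For $-\frac14\le\operatorname{Im}w\le0$, the pole of $(\delta_w)_*v$ lies outside $\overline{\mathbb D}$. By (3), the function
$$w\longmapsto\big\langle L((\delta_w)_*v)^*\Delta^{i\bar w}\zeta,\ \Delta^{iw}W_s\Omega\big\rangle$$
is continuous on this strip and holomorphic inside it. By Möbius covariance it is constant for real $w$, so it is constant. Since $L(v)\Omega=0$, its values at $w=0$ and $w=-i/4$ are the two sides of (6).

By Runge's theorem, a general $v$ is a uniform limit of such fields on a neighbourhood of $\overline B$. Both sides of (6) pass to the limit, which proves the claim.

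Finally take $v=v_s$ and integrate in $s$. The vectors $\eta$ are total, and $L(r_*v_s)[W_s]$ is continuous in $H_j^\infty$. The lemma follows. ∎

Call $p$ *admissible* if it is injective and holomorphic near $\overline B$, and maps $\overline I$ into $S^1$ preserving orientation. We also write $p$ for an extension of $p|_I$ to an element of $\widetilde{\rm Diff}$. An annulus has *length* $\ell$ if it is conformally equivalent to $\{e^{-\ell}\le|z|\le1\}$.

**Proposition 3 (welding formula).** *Let $(p_s,q_s)_{0\le s\le1}$ be a smooth family of pairs of admissible maps such that*

* *$p_s(\overline B)$ and $q_s(\overline B)$ are disjoint;*
* *$p_s(I)$ and $q_s(I)$ do not depend on $s$;*
* *$p_0$ and $q_0$ are Möbius maps.*

*Let $\ell$ be the length of the annulus $\widehat{\mathbb C}\setminus(p_1(B)\cup q_1(B))$. There is a real number $\kappa$, depending only on the family, with the following property. For every net and every sector $j$, there are unitaries $u,u'$ on $H_j$ such that*
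$$\langle p_1(V)\Omega,\,q_1(W)\Omega\rangle=e^{c\kappa}\,\langle u[V],\,e^{-\ell L_0}u'[W]\rangle\qquad(V,W\in X_j).$$

*Proof.* We have $g_\varepsilon(V)\to V$ strongly as $\varepsilon\downarrow0$. By (5), we may therefore assume that $V$ and $W$ are localized in a relatively compact subinterval of $I$.

Compose all the maps with one Möbius map. We may then assume that $p_0=-\delta_t$ and $q_0=g_a\delta_{t'}$, with $a>0$. Changing the lifts only introduces a phase.

Let $F_s$ map $\widehat{\mathbb C}\setminus(p_s(B)\cup q_s(B))$ conformally onto $\{e^{-\ell_s}\le|z|\le1\}$, with $\partial q_s(B)$ going to the inner circle. Choose $F_s$ smooth in $s$ up to the boundary, with $F_0=r$ and $\ell_0=a$. This is possible because $\log|F_s|$ is obtained from a Dirichlet problem on a smoothly varying smooth domain. The vector field $w_s=\dot F_s\circ F_s^{-1}$ is holomorphic in the round annulus and smooth up to its boundary.

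Put $\iota(z)=1/z$, $P_s=p_s\circ r^{-1}\circ\iota$ and $Q_s=q_s\circ r^{-1}$. The welding diffeomorphisms of $S^1$ are
$$\psi_s^+=F_s\circ P_s,\qquad\psi_s^-=e^{\ell_s}F_s\circ Q_s.$$
Set $V_s=p_s^{-1}p_1(V)$ and $W_s=q_s^{-1}q_1(W)$, and
$$x_s=U(\psi_s^+)[V_s],\qquad y_s=e^{-\ell_sL_0}U(\psi_s^-)[W_s].$$

*The initial value.* We have $\psi_0^+=-\delta_t$ and $\psi_0^-=\delta_{t'}$. Rotation by $\pi$ inverts $\Delta$, so (5) gives
$$\langle e^{i\pi L_0}V'\Omega,\,g_a(W')\Omega\rangle=\langle e^{i\pi L_0}[V'],\,e^{-aL_0}[W']\rangle\qquad(V',W'\in X_j).$$
Take $V'=\delta_t(V_0)$ and $W'=\delta_{t'}(W_0)$. This shows that $\langle x_0,y_0\rangle=\langle p_1(V)\Omega,q_1(W)\Omega\rangle$, up to a phase independent of $V$ and $W$.

*The derivative.* We suppress $s$ where convenient. On $I$, the velocity of $q_s^{-1}q_1$ is $-\dot q/q'$. Lemma 2 therefore gives
$$\tfrac d{ds}[W_s]=-L(\dot Q/Q')[W_s].$$
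The field $r_*(\dot p/p')$ is invariant under complex conjugation. Its reflection in $S^1$ is therefore its image under $\iota$, which is $\dot P/P'$. Hence
$$\tfrac d{ds}[V_s]=L(\dot P/P')^*[V_s].$$
On $S^1$, the chain rule gives
$$\dot\psi^+\circ(\psi^+)^{-1}-\psi^+_*(\dot P/P')=w(z),$$
$$\dot\psi^-\circ(\psi^-)^{-1}-\psi^-_*(\dot Q/Q')=\dot\ell\,z+e^{\ell}w(e^{-\ell}z).$$
Now use (1) and $e^{-\ell L_0}L_n=e^{n\ell}L_ne^{-\ell L_0}$. The term $\dot\ell z$ cancels the derivative of $e^{-\ell L_0}$, and we get
$$\dot x_s=\big(-L(w_s)^*+c\beta_s^+\big)x_s,\qquad\dot y_s=\big(L(w_s)+c\beta_s^-\big)y_s.$$
The scalars $\beta_s^\pm$ come from the Schwarzian cocycle, so they depend only on the family of maps. Therefore
$$\tfrac d{ds}\langle x_s,y_s\rangle=c\,\big(\overline{\beta_s^+}+\beta_s^-\big)\langle x_s,y_s\rangle.$$
Take $\kappa=-\operatorname{Re}\int_0^1(\beta_s^++\beta_s^-)\,ds$, and absorb all phases into $u$. ∎

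## 4. The double cover

From now on $I_1,\dots,I_4$ are the four quadrants of $S^1$. Put
$$N=\mathcal A(I_1)\vee\mathcal A(I_3),\quad\tilde N=\mathcal A(I_2)\vee\mathcal A(I_4),\quad M=\tilde N',\quad\tilde M=N'.$$
The rotation $G=e^{i\pi L_0/2}$ exchanges $N\subset M$ with $\tilde N\subset\tilde M$.

Let $\lambda_1,\lambda_3\in\widetilde{\rm Diff}$ extend the two branches $I\to I_1$ and $I\to I_3$ of the square root. By the split property, there is a faithful normal state $\varphi$ on $N$ with
$$\varphi(\lambda_1(x)\lambda_3(y))=\omega(x)\omega(y)\qquad(x,y\in\mathcal A(I)).$$
Put $\tilde\varphi=\varphi\circ\operatorname{Ad}G^*$ on $\tilde N$.

As in [LX, KL], the operators $\frac12L_{\pm2}$ and $\frac12L_0+\frac c{16}$ generate a positive energy representation $U^{(2)}$ of the universal cover of the Möbius group on $H_0$. It implements the lifts of Möbius maps through $z\mapsto z^2$. Define $D^{it}=U^{(2)}(\delta_t)$.

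By Bisognano–Wichmann, the hypotheses of Lemma 1 hold. We obtain a weight $\Psi$ on $M$ with $d\Psi/d\tilde\varphi=D$, and
$$\Psi(1)=\mu^{1/2}\in[1,\infty],\qquad\Psi=\mu^{1/2}\varphi\circ E\ \text{ if }\mu<\infty.\tag{7}$$

For $b>0$, put $\xi_b=U^{(2)}(g_b)^*\Omega$. Define $b'>0$ by $\sinh b\,\sinh b'=1$. For $V,W\in X_j$, put
$$m(V,W)=\lambda_1(V)^*\lambda_3(W)\in M.$$

**Lemma 4.** *There are real functions $\ell(b)$ and $\kappa(b)$, independent of the net, with the following properties.*

*(a) $\omega_{\xi_b}(m(V,W))=\langle[V],K_j[W]\rangle$, where $K_j=e^{c\kappa(b)}u^*e^{-\ell(b)L_0}u'$ for some unitaries $u,u'$ on $H_j$.*

*(b) $\ell(b)\ell(b')=\pi^2$, and $\ell$ maps $(0,\infty)$ onto itself.*

*(c) $D^{-1/4}\xi_b=(\sinh b)^{-c/16}\,G\xi_{b'}$.*

*Proof.* (a) We have $\omega_{\xi_b}(m(V,W))=\langle p(V)\Omega,q(W)\Omega\rangle$, where $p=\sqrt{g_b}$ and $q=-p$. Let $\nu$ run from $1$ to $\frac12$, and put
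$$p_\nu=e^{i\pi/4}(-ig_{b(\nu)})^\nu,\qquad q_\nu=-p_\nu,$$
with $b(\nu)\geq b$ chosen so that $p_\nu(I)=p(I)$.

The disc $g_{b(\nu)}(\overline B)$ is orthogonal to $S^1$, so it lies in the closed sector spanned by $g_{b(\nu)}(I)$. Hence $p_\nu(\overline B)$ lies in the open first quadrant and $q_\nu(\overline B)$ in the open third quadrant. The maps are Möbius at $\nu=1$, and they equal $p,q$ at $\nu=\frac12$. Apply Proposition 3.

(b) Put $y=\tanh(b/2)$ and $y'=\tanh(b'/2)$, so that $y'=(1-y)/(1+y)$. Then
$$g_b^{-1}(0)=-iy,\qquad r^{-1}(-iy)=iy'.$$
The annulus $\widehat{\mathbb C}\setminus(p(B)\cup q(B))$ is symmetric in $S^1$. Its part inside $\overline{\mathbb D}$ is therefore conformally a $\pi\times\ell(b)$ rectangle.

The map $z\mapsto g_b^{-1}(z^2)$ presents this rectangle as the double cover of the lower half-disc, branched at $-iy$. The sides of length $\pi$ lie over the diameter. The sides of length $\ell(b)$ lie over the arc.

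The automorphism $-r^{-1}$ of the lower half-disc exchanges the diameter with the arc, and sends $-iy$ to $-iy'$. Thus $\ell(b)/\pi=\pi/\ell(b')$. Also $\ell$ is continuous, and $\ell(b)\to\infty$ as $b\to\infty$. So $\ell$ is onto.

(c) The vacuum is a lowest weight vector of weight $c/16$ for $U^{(2)}$. With $\Omega(z)=e^{zL_{-2}/2}\Omega$, we have
$$\xi_b=(1-y^2)^{c/16}\,\Omega(-iy),\qquad G\xi_{b'}=(1-y'^2)^{c/16}\,\Omega(iy').$$
By (3), $D^{-1/4}\Omega(-iy)=\big(2/(1+y)^2\big)^{c/16}\Omega(iy')$. Now use $1-y'^2=4y/(1+y)^2$ and $\sinh b=2y/(1-y^2)$. ∎

Define
$$Z_j(b)=\|K_j\|_{\rm HS}^2=e^{2c\kappa(b)}\operatorname{Tr}_{H_j}e^{-2\ell(b)L_0}\in(0,\infty].$$
By (N1), $Z_0(b)$ is finite.

**Lemma 5.** *(a) For every net, $\omega_{\xi_b}|_N$ has an $L^2$-density with respect to $\varphi$, of squared norm $Z_0(b)$.*

*(b) Let $\mu<\infty$, and let $\mathcal H_j\subset L^2(M)$ be the closed span of the vectors $\Lambda(m(V,W))$ with $V,W\in X_j$. The $\mathcal H_j$ are irreducible $N$–$N$ bimodules which reduce $\Delta_\Psi$, and $L^2(M)=\bigoplus_j\mathcal H_j$. If $\omega_{\xi_b}|_M$ has an $L^2$-density with respect to $\Psi$, then its component in $\mathcal H_j$ has squared norm $S_{0j}Z_j(b)$.*

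*Proof.* (b) Let $Y:H_k\to H_j$ intertwine $\mathcal A(I_1')$, and let $W\in X_j(I_3)$ and $W'\in X_k(I_3)$. We claim that
$$E(W^*YW')=\delta_{jk}\,E_j(Y)\,W^*W'.\tag{8}$$
It suffices to treat unitary $W$ and $W'$, with $W=W'$ when $j=k$. In $N=\mathcal A(I_1)\bar\otimes\mathcal A(I_3)$, the left side intertwines the endomorphisms $W'^*\pi_k(\cdot)W'$ and $W^*\pi_j(\cdot)W$ of the second factor. By (N2), it vanishes if $j\ne k$, and it lies in $\mathcal A(I_1)$ if $j=k$. In the latter case, $Y\mapsto E(W^*YW)$ is a normal conditional expectation onto $\mathcal A(I_1)$, so it equals $E_j$. This proves (8).

By (8), the spaces $\mathcal H_j$ are mutually orthogonal. They are nonzero sub-bimodules. By (N2), they are therefore irreducible and exhaust $L^2(M)$. By (4), (7) and (8), the map
$$\Lambda(m(V,W))\longmapsto S_{0j}^{-1/2}\,|W\Omega\rangle\langle\Delta^{1/2}V\Omega|$$
preserves inner products. It has dense range, so it identifies $\mathcal H_j$ with the Hilbert–Schmidt operators on $H_j$.

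We have $\sigma_t^\Psi(m(V,W))=m(\delta_t(V),\delta_t(W))$. So $\Delta_\Psi^{it}$ preserves $\mathcal H_j$ and acts on it as $\operatorname{Ad}\Delta^{it}$. Hence
$$\widehat{m(V,W)}\longmapsto S_{0j}^{-1/2}\,|[W]\rangle\langle[V]|.$$
By Lemma 4(a), the $j$-th component of an $L^2$-density must be $S_{0j}^{1/2}K_j^*$.

(a) Take $V,W\in\mathcal A(I)$. By the definition of $\varphi$, the same map without the factor $S_{00}^{-1/2}$ identifies $L^2(N,\varphi)$ with the Hilbert–Schmidt operators on $H_0$. The operator $K_0^*$ is Hilbert–Schmidt, and it is the required density. ∎

## 5. The rectangle

The vacuum is cyclic and separating for $M$. So we may identify $H_0$ with $L^2(M)$, where $\tilde N$ acts by right multiplication. We then regard $\tilde\varphi$ as a state on $M$, and $D^{it}\eta=\Psi^{it}\eta\,\tilde\varphi^{-it}$. Put $\eta_b=D^{-1/4}\xi_b$.

**Proposition 6.** *For every net and every $b>0$, there is $R\in L^4(M)$ with $\eta_b=R\tilde\varphi^{1/4}$. The state $\omega_{\xi_b}|_M$ has $L^2$-density $h_b=RR^*$ with respect to $\Psi$, and*
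$$\|h_b\|^2=(\sinh b)^{-c/4}Z_0(b').\tag{9}$$

*Proof.* By Lemmas 4(c) and 5(a), the functional $\omega_{\eta_b}|_{\tilde N}$ has an $L^2$-density $k\ge0$ with respect to $\tilde\varphi$, and $\|k\|^2$ is the right side of (9). This means that
$$\eta_b^*\eta_b=\tilde\varphi^{1/4}k\,\tilde\varphi^{1/4}.$$
By polar decomposition, $\eta_b=uk^{1/2}\tilde\varphi^{1/4}$ for a partial isometry $u\in M$ whose initial projection is the support of $k$. Put $R=uk^{1/2}$, so that $R^*R=k$.

Apply (W1) to the weight $\Psi\oplus\tilde\varphi$ on $M_2(M)$. For $a\in\mathfrak n$ and $y\in M$, it gives
$$D^{1/4}(a^*y\tilde\varphi^{1/2})=(a\Psi^{1/4})^*y\tilde\varphi^{1/4}.$$
Pairing with $\eta_b$ yields $\langle y\tilde\varphi^{1/2},a\xi_b\rangle=\langle y\tilde\varphi^{1/2},(a\Psi^{1/4})R\rangle$. Hence $a\xi_b=(a\Psi^{1/4})R$.

By (W1) again, $\omega_{\xi_b}(a^*a')=\langle RR^*,\widehat{a^*a'}\rangle$ for all $a,a'\in\mathfrak n$. So $RR^*$ is the $L^2$-density. Finally, $\|RR^*\|_2=\|R^*R\|_2=\|k\|$. ∎

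## 6. Proof of Theorem A

Let $\mu<\infty$. By Proposition 6 and Lemma 5(b), every $Z_j(b)$ is finite. Since $\ell$ is onto, all characters converge. Moreover, (9) reads
$$\sum_jS_{0j}Z_j(b)=(\sinh b)^{-c/4}Z_0(b').$$
We obtain the other rows of $S$ by inserting a charge transporter. This computation is related to the identification of $S$ with a subfactor Fourier transform in [LiX].

**Step 1: the transporter.** Fix $j$ and unitaries $V\in X_j(I_1)$ and $W\in X_j(I_3)$. Put $\rho=W^*\pi_j(\cdot)W$. Let $\bar\rho$ be a conjugate of $\rho$ localized in $I_3$, and let $s\in\mathcal A(I_3)$ be an isometry in $\operatorname{Hom}({\rm id},\rho\bar\rho)$. Put
$$u=V^*W,\qquad v=us\in M.$$
Then $va=V^*\pi_j(a)V\,v$ for $a\in\mathcal A(I_1)$, and $va=\bar\rho(a)v$ for $a\in\mathcal A(I_3)$. So $vN\subset Nv$.

Apply (8) with $I_1$ and $I_3$ exchanged. It shows that $E(vv^*)$ is the standard left inverse of $\rho$ evaluated at $ss^*$, which is $d_j^{-2}$.

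Thus $L^2(N)v$ is a nonzero closed sub-bimodule of $\mathcal H_j$, and so it equals $\mathcal H_j$. The orthogonal projection onto it is $x\mapsto d_j^2E(xv^*)v$. By Lemma 5(b),
$$\|E(h_bv^*)\|^2=d_j^{-2}S_{0j}Z_j(b).\tag{10}$$

**Step 2: monodromy.** Let $x=Y^*Y'$, with $Y\in X_k(I_2)$ and $Y'\in X_k(I_4)$. We claim that
$$v^*xv=\nu_k\,x,\qquad\nu_k=\frac{S_{jk}}{d_jS_{0k}}.\tag{11}$$
The two conventions for the braiding replace $S$ by its complex conjugate. We will see that this makes no difference.

Since $v$ commutes with $\tilde N$, we may assume that $Y$ and $Y'$ are unitary. Work in the interval $I_4'$, where $I_1<I_2<I_3$. The endomorphism $\sigma=Y^*\pi_k(\cdot)Y$ is localized in $I_2$. We have $xu=\sigma(u)x$ and $xs=sx$, so
$$v^*xv=s^*\,u^*\sigma(u)\,s\;x.$$
The unitary $u$ moves $\rho$ from the right of $\sigma$ to its left. By the definition of the braiding, $u^*\sigma(u)$ is the monodromy of $\rho$ and $\sigma$. Since $\sigma(s)=s$, compression by $s$ is the normalized partial trace over $\rho$. The result is the scalar $\operatorname{Tr}(\text{monodromy})/(d_jd_k)$, which proves (11).

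**Step 3: one inner product, computed in two ways.** Let $\tilde\Psi=\Psi\circ\operatorname{Ad}G^*$ on $\tilde M$. Let $J$ be the modular conjugation of $L^2(M)$. The map $x\mapsto Jx^*J$ is an anti-isomorphism of $\tilde M$ onto the basic construction $M_1=\langle M,e\rangle$. It carries $\tilde\Psi$ to $\mu^{1/2}\tilde\varphi\circ E_1$, where $E_1:M_1\to M$ is the dual expectation. It carries $\omega_\eta$ to $\omega_{\eta^*}$.

Embed $L^p(N)\subset L^p(M)\subset L^p(M_1)$ by means of the expectations. We have $exe=E(x)e$ for $x\in L^p(M)$, and $\operatorname{tr}(xe)=\mu^{-1}\operatorname{tr}(x)$ for $x\in L^1(M)$. For $a,a'\in M$ and $\eta\in L^2(M)$, it follows that
$$\omega_{\eta^*}(aea')=\operatorname{tr}\big(\eta\,a\,E(a'\eta^*)\big)=\mu\operatorname{tr}(\eta^*e\eta\;aea').$$
So $\omega_{\eta^*}=\mu\,\eta^*e\eta$ in $L^1(M_1)$.

Apply this to $\eta_b=R\tilde\varphi^{1/4}$ and to $v\eta_b=vR\tilde\varphi^{1/4}$. We find that $\omega_{\eta_b}|_{\tilde M}$ and $\omega_{v\eta_b}|_{\tilde M}$ have $L^2$-densities $\tilde h$ and $\tilde h_v$ with respect to $\tilde\Psi$. In $L^2(M_1)$ they are
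$$\tilde h=\mu^{3/4}R^*eR,\qquad\tilde h_v=\mu^{3/4}R^*v^*evR.$$
Cyclicity of the trace and (10) give
$$\langle\tilde h_v,\tilde h\rangle=\mu^{3/2}\operatorname{tr}(e\,h_bv^*\,e\,vh_b)=\mu^{1/2}\|E(h_bv^*)\|^2=Z_j(b)/d_j.$$

On the other hand, rotate Lemma 5(b) by $G$ and use Lemma 4(c). The $k$-th component of $\tilde h$ then has squared norm $(\sinh b)^{-c/4}S_{0k}Z_k(b')$. By (11), the $k$-th component of $\tilde h_v$ is $\bar\nu_k$ times that of $\tilde h$. Comparing the two computations, we get
$$Z_j(b)=(\sinh b)^{-c/4}\sum_kS_{jk}Z_k(b').\tag{12}$$
All the $Z_k$ are real, so (12) holds for both $S$ and $\bar S$.

**Step 4: the anomaly.** Put $t=\ell(b)/\pi$ and $a(b)=2\kappa(b)-\pi t/12$. Then $Z_j(b)=e^{ca(b)}\chi_j(it)$. By Lemma 4(b), equation (12) becomes
$$\chi_j(it)=\Big((\sinh b)^{-1/4}e^{a(b')-a(b)}\Big)^{c}\ \sum_kS_{jk}\chi_k(i/t).$$

The positive number in parentheses does not depend on the net, so one example determines it. (A similar calibration is used in [Xu2].) The $E_8$ lattice net has $c=8$ and $\mu=1$ [DX]. Its character $E_4/\eta^8$ is invariant under $\tau\mapsto-1/\tau$. Therefore
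$$(\sinh b)^{-1/4}e^{a(b')}=e^{a(b)}.\tag{13}$$
This proves Theorem A on the imaginary axis. Both sides are holomorphic, so it holds on the whole upper half-plane. ∎

## 7. Proof of Theorem B

Now $\mathcal A$ is arbitrary, and $\Psi$ may be infinite.

**Lemma 7.** $\lim_{b\to\infty}\|h_b\|^2=1/\Psi(1)$.

*Proof.* Let $\alpha_b=\operatorname{Ad}U^{(2)}(g_b)$. The algebras $\alpha_b(M)\subset M$ decrease as $b$ grows. Their commutants are generated by the algebras of two intervals, and these intervals increase to complementary semicircles. By Haag duality and factoriality,
$$\bigcap_b\alpha_b(M)=\mathbb C1.\tag{14}$$

*Invariance of $\Psi$.* Let $m\in M_+$ with $\Psi(m)<\infty$. The branches of the square root identify $\tilde N$ with $\mathcal A(I')\bar\otimes\mathcal A(I')$, and the GNS space of $\tilde\varphi$ with $H_0\otimes H_0$. Write $m=XX^*$, where $X:H_0\otimes H_0\to H_0$ is an $\tilde N$-module map. Since $g_b^{-1}I'\subset I'$, the operator
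$$X_b=U^{(2)}(g_b)\,X\,\big(U(g_b)\otimes U(g_b)\big)^*$$
is again an $\tilde N$-module map, and $X_bX_b^*=\alpha_b(m)$. The definition of the spatial derivative and (2) give
$$\Psi(\alpha_b(m))=\|D^{1/2}U^{(2)}(g_b)X(\Omega\otimes\Omega)\|^2=\|D^{1/2}X(\Omega\otimes\Omega)\|^2=\Psi(m).$$
In particular, $\Psi\circ\alpha_b\le\Psi$ on $M_+$.

*Contractions.* On the core $\Lambda(\mathfrak m)$ of $\Delta_\Psi^{1/2}$, the map $\Lambda(m)\mapsto\Lambda(\alpha_b(m))$ preserves both $\|\cdot\|$ and $\|\Delta_\Psi^{1/2}\cdot\|$. By interpolation, $C_b\widehat m=\widehat{\alpha_b(m)}$ defines a contraction $C_b$ of $L^2(M)$. Since $\omega_{\xi_{b+1}}=\omega_{\xi_1}\circ\alpha_b$, we have $h_{b+1}=C_b^*h_1$.

*The limit.* Let $0\le x\le1$ with $\Psi(x)<\infty$. Then $f_x\circ\alpha_b\le\Psi$. By (W2), $f_x\circ\alpha_b=f_{x_b}$ for some $0\le x_b\le1$ with $\Psi(x_b)=\Psi(x)$. Thus $C_b^*\widehat x=\widehat{x_b}$, and
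$$\|C_b^*\widehat x\|^2=f_{x_b}(x_b)=f_x(\alpha_b(x_b)).$$

By (14), every $\sigma$-weak cluster point of $\alpha_b(x_b)$ as $b\to\infty$ is a scalar $\theta$. We also know that $\Psi(\alpha_b(x_b))=\Psi(x)$. If $\Psi(1)=\infty$, lower semicontinuity of $\Psi$ forces $\theta=0$. If $\Psi(1)<\infty$, continuity gives $\theta=\Psi(x)/\Psi(1)$. In both cases,
$$\|C_b^*\widehat x\|^2\longrightarrow\Psi(x)^2/\Psi(1).$$
By scaling, this holds for all positive $x\in\mathfrak m$.

Now approximate the positive vector $h_1$ by such vectors $\widehat x$, and use $\|C_b\|\le1$. If $\Psi$ is infinite, this gives $\|h_b\|\to0$. If $\Psi$ is finite, then $\Psi(x)=\langle\widehat x,\widehat1\rangle$ approaches $\langle h_1,\widehat1\rangle=1$, and the limit is $1/\Psi(1)$. ∎

Put $t=\ell(b)/\pi$. Combining (7), (9), (13) and Lemma 7, we get
$$e^{2c\kappa(b)}\,e^{-\pi ct/12}\,\chi_0(i/t)=\|h_b\|^2\longrightarrow\mu^{-1/2}\qquad(b\to\infty).$$
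For the $E_8$ net, $\mu=1$ and $e^{-\pi ct/12}\chi_0(i/t)=e^{-\pi ct/12}\chi_0(it)\to1$. Hence $\kappa(b)\to0$.

Since $\kappa$ does not depend on the net, $e^{-\pi ct/12}\chi_0(i/t)\to\mu^{-1/2}$ as $t\to\infty$ for every net. Replacing $t$ by $1/t$ gives Theorem B. ∎

## 8. Proof of Corollary C

(1) By Theorem B, $\operatorname{Tr}e^{-2\pi tL_0}\le Ce^{\pi c/(12t)}$ for all $t>0$. Bound the trace below by its $n$-th term, and take $t=\sqrt{c/(24n)}$.

(2) We have $\chi_j(it)=\sum_kS_{jk}\chi_k(i/t)$. As $t\downarrow0$, the vacuum term dominates, because the other sectors have positive lowest weight [KL]. The ratio therefore tends to $S_{j0}/S_{00}=d_j$.

(3) Let $\Theta=\operatorname{diag}(e^{2\pi ih_j})$, and write $\sum_jd_j^2e^{2\pi ih_j}=\mu^{1/2}e^{2\pi ic_0/8}$. By [Re] and the spin-statistics theorem [GL], $(S\Theta)^3=e^{2\pi ic_0/8}S^2$.

The nonzero vector $\chi=(\chi_j)$ satisfies $\chi(\tau+1)=e^{-2\pi ic/24}\Theta\chi(\tau)$, and $S^2\chi=\chi$ by Theorem A. The map $\tau\mapsto-1/(\tau+1)$ has order three. Hence $\chi=e^{2\pi i(c_0-c)/8}\chi$, so $c\equiv c_0\pmod 8$.

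(4) By (3), $c$ is $8$ or $16$. By Theorem A, $\eta^c\chi_0$ is a modular form of weight $c/2$ with constant term $1$, so it equals $E_4^{c/8}$. By [HT1, HT2], the net is generated by a simple unitary VOA $\mathcal V$ with this character. In particular, $\dim\mathcal V_1=31c$. The rest is a standard argument; compare [DM].

The Lie algebra $\mathcal V_1$ is reductive, and its Sugawara central charge is at most $c$. An abelian summand has dimension equal to its central charge. A simple summand $\mathfrak g$ of level $k\ge1$ and central charge $c_{\mathfrak g}$ has
$$\dim\mathfrak g=(1+h^\vee/k)\,c_{\mathfrak g}.$$
The bound $c_{\mathfrak g}\le16$ forces $h^\vee\le30$, with equality only for $E_8$ and $D_{16}$.

Since $\dim\mathcal V_1=31c$, the Lie algebra $\mathcal V_1$ must be of type $E_8$, $E_8\oplus E_8$ or $D_{16}$, at level one and with central charge $c$. So $\mathcal V$ is a simple conformal extension of a root lattice VOA, and hence is itself a lattice VOA. Its character forces the lattice to be unimodular. The unitary structure of $\mathcal V$ is unique up to isomorphism [CKLW], so the net is the corresponding lattice net. ∎
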